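\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{ques}[theorem]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{mainagain}{Theorem 1.2}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dee}{\mathcal{D}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Strong coloring dense graphs]{Strong coloring dense graphs: the exact bound $2\Delta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
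Take an $n$-vertex graph of maximum degree $\Delta$, and turn some disjoint sets of at most $2\Delta$ vertices into cliques. We prove that the result is $2\Delta$-colorable whenever $n\le\Delta^{1+\varepsilon}$, where $\varepsilon>0$ is an absolute constant. Thus the \emph{Strong Coloring Conjecture} holds exactly in this range. The range includes all large graphs of linear maximum degree, for which an asymptotic version was known.
\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and simple throughout. Following McDonald and Puleo \cite{MP}, we say that $G$ arises from $H$ by \emph{gluing in} disjoint cliques if there are pairwise disjoint sets $Y_1,\dots,Y_q\subseteq V(H)$ such that $G$ consists of $H$ and all missing edges inside each $Y_i$. Our subject is the following question.

\begin{ques}\label{ques}
Let $\Delta(H)\le\Delta$, and let $G$ arise from $H$ by gluing in disjoint cliques of order at most $2\Delta$. Must $G$ be $2\Delta$-colorable?
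\end{ques}

No smaller number can replace $2\Delta$, since gluing a clique onto each side of $K_{\Delta,\Delta}$ produces $K_{2\Delta}$. The case $\Delta=2$ is the ``cycles plus $K_4$'s'' problem, a relative of the cycle-plus-triangles theorem of Fleischner and Stiebitz \cite{FS}. McDonald and Puleo \cite{MP} solved it when $H$ has at most three triangles or at most one longer odd cycle, and Dalal, McDonald and Shan \cite{DMS} reduced it to a $3$-coloring problem. Our main result answers Question~\ref{ques} for all graphs that are not too sparse.

\begin{theorem}\label{thm:main}
There is a constant $\varepsilon>0$ with the following property. If $\Delta(H)\le\Delta$ and $|V(H)|\le\Delta^{1+\varepsilon}$, and $G$ arises from $H$ by gluing in disjoint cliques of order at most $2\Delta$, then $\chi(G)\le2\Delta$.
\end{theorem}

Question~\ref{ques} is usually phrased in terms of strong coloring, a notion due to Alon \cite{Alon} and Fellows \cite{Fel}. Add to $H$ the fewest isolated vertices that make its order divisible by $k$. Then $H$ is \emph{strongly $k$-colorable} if, for every partition of the enlarged vertex set into parts of size $k$, some proper $k$-coloring uses every color on every part. The least such $k$ is the \emph{strong chromatic number} $s\chi(H)$. Question~\ref{ques} is then a form of the following conjecture, for which see \cite{ABZ,Hax04}.

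\begin{conjecture}[Strong Coloring Conjecture]\label{conj}
Every graph $H$ with at least one edge satisfies $s\chi(H)\le2\Delta(H)$.
\end{conjecture}

The added isolated vertices can always be colored last, so Theorem~\ref{thm:main} has the following consequence.

\begin{corollary}\label{cor}
Conjecture~\ref{conj} holds for all graphs $H$ with $|V(H)|\le\Delta(H)^{1+\varepsilon}$. In particular, for each $\gamma>0$ it holds for all sufficiently large graphs $H$ with $\Delta(H)\ge\gamma|V(H)|$.
\end{corollary}

For an $n$-vertex graph $H$ of maximum degree $\Delta$, Haxell proved that $s\chi(H)\le3\Delta-1$ \cite{Hax04}, and later that $s\chi(H)\le(11/4+o(1))\Delta$ \cite{Hax08}. A fractional form of the conjecture is due to Aharoni, Berger and Ziv \cite{ABZ}. The work closest to ours concerns dense graphs. Axenovich and Martin \cite{AM} and Johansson, Johansson and Markstr\"om \cite{JJM} proved the conjecture for $\Delta\ge n/6$. Lo and Sanhueza-Matamala \cite{LS} proved that $s\chi(H)\le(2+o(1))\Delta$ when $\Delta\ge\gamma n$ for a fixed $\gamma>0$. Corollary~\ref{cor} removes their error term and allows the number of parts to be a power of $n$.

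The proof has two ingredients. Call a graph $F$ \emph{$k$-heavy} if it has an edge and $d_F(u)+d_F(v)>k$ for every edge $uv$ of $F$.

\begin{theorem}\label{thm:prime}
If $k+1$ is an odd prime and $H$ has no $k$-heavy subgraph, then $H$ is strongly $k$-colorable.
\end{theorem}

This has no density hypothesis, so in passing it answers Question~\ref{ques} when $2\Delta+1$ is prime, and in particular when $\Delta=2$. What matters for us is that it tolerates vertices of degree larger than $k/2$. We will split $H$ at random into classes to which it applies. Degrees within a class then fluctuate by about $\sqrt\Delta$, but heavy subgraphs can be avoided without spending any extra colors.

\begin{theorem}\label{thm:split}
There is a constant $c>0$ such that the following holds for all large $\Delta$. Let $H$ be a $\Delta$-regular graph on at most $\Delta^{1+c}$ vertices, and let $V_1,\dots,V_m$ partition $V(H)$ into parts of size $2\Delta$. Then there are positive integers $D_1,\dots,D_r$ with sum $\Delta$ and a partition $S_1,\dots,S_r$ of $V(H)$ such that, for every $j$, the number $2D_j+1$ is prime, $|S_j\cap V_i|=2D_j$ for all $i$, and $H[S_j]$ has no $2D_j$-heavy subgraph.
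\end{theorem}

The idea behind Theorem~\ref{thm:split} is as follows. A heavy subgraph of a random class must occupy almost all of that class within some nearly isolated piece of $H$. Moreover, the class must exceed its fair share of this piece by almost one whole vertex. Rounding can hold each excess to about one vertex, and a suitable choice of the numbers $D_j$ holds it far enough below one.

We do not prove Conjecture~\ref{conj} in full: our results leave out the graphs with $n>\Delta^{1+\varepsilon}$ and $2\Delta+1$ composite.

Section~\ref{sec:prime} proves Theorem~\ref{thm:prime}. Section~\ref{sec:blocks} identifies the nearly isolated pieces of $H$, and Section~\ref{sec:round} gives two lemmas that choose the class sizes and the random partition. We analyze this partition in Section~\ref{sec:random}, and we deduce Theorems~\ref{thm:split} and~\ref{thm:main} in Section~\ref{sec:final}.

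\section{Graphs with no heavy subgraph}\label{sec:prime}

Here we prove Theorem~\ref{thm:prime}. We use the graph polynomial, as in Alon and Tarsi \cite{AT} and in \cite{FS}. Numbers that are one less than a prime play a similar role in the work of Glynn \cite{Glynn} on Latin squares and of Blagojevi\'c, Matschke and Ziegler \cite{BMZ} on the colored Tverberg problem, and those results suggested the approach.

Let $p=k+1$. All polynomials in this section are over $\mathbb F_p$, and $\partial$ denotes the sum of the partial derivatives with respect to all variables. Thus $\partial$ is a derivation, it annihilates the difference of any two variables, and $\partial^p=0$. The next lemma is a case of the classical decomposition of tensor products for the cyclic group of order $p$ (see Green \cite{Green}). We prove it directly.

\begin{lemma}\label{lem:tensor}
Let $0\le a,b\le p-1$ and $s=a+b+2-p\ge1$. The space of polynomials of degree at most $a$ in $x$ and at most $b$ in $y$ is a direct sum $\mathcal A\oplus\mathcal B$ of $\partial$-invariant subspaces, where every member of $\mathcal B$ is divisible by $x-y$, and $\mathcal A$ has a basis of the form $\{\partial^ie_j:0\le i<p,\ 0\le j<s\}$.
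\end{lemma}

\begin{proof}
Let $\mathcal B$ consist of the multiples of $(x-y)^s$ in the space. It is $\partial$-invariant, and its codimension is $(a+1)(b+1)-(a+1-s)(b+1-s)=sp$.

For $0\le j<s$, let $e_j=x^ay^t$, where $t=p-1+j-a$, so that $0\le t\le b$ and $j\le a$. The polynomial $\partial^{p-1}e_j$ is homogeneous of degree $j<p$ and is annihilated by $\partial$. Writing it in the variables $x-y$ and $y$ shows that it is a scalar multiple of $(x-y)^j$. It is nonzero, since its coefficient of $x^j$ is $\binom{p-1}{t}\,t!\,a!/j!$.

Suppose that a nontrivial combination of the $sp$ polynomials $\partial^ie_j$ lies in $\mathcal B$, and let $i_0$ be the least $i$ that occurs in it. Applying $\partial^{p-1-i_0}$ gives a nonzero polynomial of degree less than $s$ in $\mathcal B$, which is impossible. So these polynomials form a basis of a complement $\mathcal A$ of $\mathcal B$.
\end{proof}

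\begin{proof}[Proof of Theorem~\ref{thm:prime}]
After adding isolated vertices, let $V_1,\dots,V_m$ partition $V(H)$ into parts of size $k$. Order the vertices, give each vertex $v$ a variable $x_v$, and set
\[
P_H=\prod_{\substack{uv\in E(H)\\u<v}}(x_u-x_v),\qquad
\Phi=\prod_{i=1}^m\prod_{\substack{u,v\in V_i\\u<v}}(x_u-x_v).
\]
Let $f$ have degree at most $k-1$ in each variable, and let $\pi$ range over the permutations of the variables that preserve every part. Then
\begin{equation}\label{eq:alt}
\sum_\pi\operatorname{sgn}(\pi)\,\pi f=\Lambda(f)\,\Phi
\end{equation}
for a scalar $\Lambda(f)$. Indeed, the left side is divisible by $\Phi$, and $\Phi$ already has degree $k-1$ in every variable. The map $\Lambda$ is linear, and $\Lambda(\Phi)=(k!)^m\ne0$. Applying $\partial$ to \eqref{eq:alt} shows that $\Lambda(\partial f)=0$.

\begin{claim}\label{cl:g}
There is a polynomial $g$, of degree at most $k-1-d_H(v)$ in each $x_v$, such that $\partial g=0$ and $\Lambda(P_Hg)\ne0$.
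\end{claim}

\begin{proofclaim}
We use induction on the number of edges. If there are none, take $g=\Phi$. Otherwise $H$ has an edge $uv$, with $u<v$, such that $d_H(u)+d_H(v)\le k$. Let $g_0$ be the polynomial for $H-uv$. Its degrees in $x_u$ and $x_v$ are at most $a=k-d_H(u)$ and $b=k-d_H(v)$, and $a+b\ge p-1$.

Let $\mathcal R$ be the space of polynomials in the other variables that obey the required degree bounds. By Lemma~\ref{lem:tensor} we can write $g_0=g_1+g_2$, with $g_1\in\mathcal A\otimes\mathcal R$ and $g_2\in\mathcal B\otimes\mathcal R$. Both spaces are $\partial$-invariant, so $\partial g_1=\partial g_2=0$.

Write $g_1=\sum_{i,j}(\partial^ie_j)c_{i,j}$ with $c_{i,j}\in\mathcal R$. The equation $\partial g_1=0$ gives $c_{i-1,j}=-\partial c_{i,j}$ for $1\le i<p$. As $\binom{p-1}{i}=(-1)^{p-1-i}$ in $\mathbb F_p$, the Leibniz rule shows that $g_1=\partial^{p-1}h$, where $h=\sum_je_jc_{p-1,j}$. Hence
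\[
\Lambda(P_{H-uv}\,g_1)=\Lambda\bigl(\partial^{p-1}(P_{H-uv}\,h)\bigr)=0,
\]
and so $\Lambda(P_{H-uv}\,g_2)\ne0$. Now $g=g_2/(x_u-x_v)$ is as required.
\end{proofclaim}

Take $f=P_Hg$, and evaluate \eqref{eq:alt} at a point that gives the values $1,\dots,k$ to the vertices of each part. The right side is nonzero. Therefore $P_H$ is nonzero at some rearrangement of these values within the parts, and that rearrangement is the desired coloring.
\end{proof}

\section{Cells, blocks and weights}\label{sec:blocks}

From now until the end of the proof of Theorem~\ref{thm:split}, we fix $H$ and $V_1,\dots,V_m$ as in that theorem. Put $V=V(H)$, $n=|V|$ and $M=\Delta^c$, so that $n\le M\Delta$ and $m\le M/2$.

We write $\Ot(Y)$ for a quantity of absolute value at most $M^AY$, where $A$ is an absolute constant that does not depend on $c$. Only finitely many exponents $A$ occur, and we take $c$ so small that $M^A\le\Delta^{0.001}$ for all of them. Since $\Delta$ is large, constants and fixed powers of $\log\Delta$ are much smaller than $M$.

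For vectors in $\mathbb R^V$ we use the standard inner product and the norms $\|\cdot\|_1$ and $\|\cdot\|_2$. For disjoint sets $R$ and $R'$, let $e(R,R')$ be the number of edges between them. Let $\cut(R)=e(R,V\setminus R)$, and let $o_R(x)$ be the number of edges of this cut that meet $x$.

\begin{lemma}\label{lem:cells}
There is a partition of $V$ into at most $2M$ sets, called \emph{cells}, such that
\begin{enumerate}[(i)]
\item every vertex has at least $\Delta/(2M)$ neighbors in its own cell, and
\item if $\cut(Y)<\Delta^2/M^3$, then some union $R$ of cells satisfies $|Y\triangle R|\le4M\cut(Y)/\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among partitions of $V$ into sets of size at least $\Delta/2$, choose one that maximizes $q\Delta^2/M^3-t$, where $q$ is the number of sets and $t$ is the number of edges joining different sets. Then $q\le2M$, and comparison with the one-set partition gives $t\le2\Delta^2/M^2$.

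A set $Z$ with $|Z|\le\Delta/2+1$ has $\cut(Z)\ge|Z|\Delta/2$. So every cell has more than $\Delta/2+1$ vertices, and any one vertex may be moved to another cell. By maximality, no vertex has more neighbors in another cell than in its own. This proves (i).

For (ii), let $C$ be a cell, and let $Z$ be the smaller of $C\cap Y$ and $C\setminus Y$. Then $|Z|<\Delta/2$, as otherwise splitting $C$ would improve the partition. Hence $|Z|\Delta/2\le\cut(Z)\le\cut(Y)+t\le3\Delta^2/M^2$, so $|Z|\le\Delta/(4M)$. By (i), each vertex of $Z$ has at least $\Delta/(4M)$ neighbors in $C\setminus Z$. All these edges are counted by $\cut(Y)$, and summing over the cells proves (ii).
\end{proof}

Call two cells \emph{linked} if at least $\Delta^{1.01}$ edges join them. A \emph{block} is the union of the cells in one connected component of this relation. We fix an arbitrary order of the blocks. By construction,
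\begin{equation}\label{eq:cut}
\sum_{\text{blocks }W}\cut(W)=\Ot(\Delta^{1.01}).
\end{equation}
A vertex is \emph{exceptional} if it has at least $\Delta^{0.9}$ neighbors outside its block, and \emph{typical} otherwise. There are $\Ot(\Delta^{0.11})$ exceptional vertices. We partition $V$ into \emph{atoms}: each exceptional vertex is an atom by itself, and two typical vertices share an atom when they lie in the same part and the same cell. At most $M^2$ atoms consist of typical vertices.

To each block $W$ we attach three weight functions on $V$. The first is $w_W(x)=|N(x)\cap W|/\Delta$. The second is
\[
\hat w_W(x)=\begin{cases}
1&\text{if $x$ is a typical vertex of $W$,}\\
0&\text{if $w_W(x)<\Delta^{-0.1}$,}\\
w_W(x)&\text{otherwise.}
\end{cases}
\]
The last case occurs only for exceptional vertices, so $\hat w_W$ is constant on atoms. By Lemma~\ref{lem:cells}(i), the middle case does not occur in $W$. Hence $|w_W(x)-\hat w_W(x)|\le\min\{\Delta^{-0.1},o_W(x)/\Delta\}$ for all $x$, and \eqref{eq:cut} gives
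\begin{equation}\label{eq:hat}
\|w_W-\hat w_W\|_2=\Ot(\Delta^{-0.045}).
\end{equation}
Finally, let $w_W^*(x)=\hat w_W(x)$ if no earlier block $W'$ has $\hat w_{W'}(x)>0$, and let $w_W^*(x)=0$ otherwise. The functions $w_W^*$ have disjoint supports. Therefore any two of the \emph{level sets}
\[
L_W(\theta)=\{x:w_W^*(x)>\theta\}\qquad(W\text{ a block},\ 0<\theta<1)
\]
are nested or disjoint. Every part, cell and level set is a union of atoms.

\section{Two lemmas about rounding}\label{sec:round}

Suppose that $\Delta=D_1+\dots+D_r$ and that $S_1,\dots,S_r$ partition $V$. Write
\[
B_j=D_j+\dots+D_r,\quad T_j=S_j\cup\dots\cup S_r,\quad\alpha_j=D_j/\Delta,\quad y^{(j)}=\one_{S_j}-\alpha_j\one_V.
\]
We call the partition \emph{proportional} if, for every $j$ and every set $L$ that is a part or a level set,
\begin{equation}\label{eq:prop}
\Bigl|\,|S_j\cap L|-\frac{D_j}{B_j}|T_j\cap L|\,\Bigr|<1.
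\end{equation}

The first lemma selects the numbers $D_j$, using two known results. By Heath-Brown \cite[Lemma~1]{HB}, there is a constant $c_0>0$ such that, for large $x$, at least $c_0x/\log^2x$ integers $D\le x$ have $2D+1$ prime and have no prime factor smaller than $D^{1/4}$. By Kneser's theorem \cite{Kn}, nonempty subsets $X,Y$ of a finite abelian group satisfy $|X+Y|\ge|X|+|Y|-s$, where $s$ is the order of the stabilizer of $X+Y$.

\begin{lemma}\label{lem:sizes}
There are integers $D_1,\dots,D_r\ge\Delta/M^5$ with sum $\Delta$, and with each $2D_j+1$ prime, such that every proportional partition satisfies
\[
|S_j\cap V_i|=2D_j\qquad\text{and}\qquad\ip{w_W^*}{y^{(j)}}\le1-M^{-5}
\]
for all $i$ and $j$ and all blocks $W$.
\end{lemma}

\begin{proof}
In this proof $\|t\|$ is the distance from the real number $t$ to the nearest integer. Put $Q=\lceil\log^3\Delta\rceil$, $D^*=\Delta/M^4$ and $\eta=8Q/M^4$. Let $\dee_0$ be the set of integers $D\in[D^*/Q,D^*]$ such that $2D+1$ is prime and every prime factor of $D$ exceeds $\Delta^{1/5}$. Heath-Brown's result gives $|\dee_0|\ge D^*/Q$. Say that an integer $\ell$ is \emph{bad for $D$} if
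\[
\|D\ell/\Delta\|<\eta\qquad\text{and}\qquad\|\ell/\Delta\|>1/(2D^*).
\]

\begin{claim}\label{cl:bad}
Each $\ell$ is bad for at most $120QD^*/M^2$ members of $\dee_0$.
\end{claim}

\begin{proofclaim}
Put $\gamma=\ell/\Delta$. We may assume that $\|\gamma\|>1/(2D^*)$. Let $s$ be the least positive integer with $\|s\gamma\|<2\eta$, and put $\kappa=\|s\gamma\|$. Two integers for which $\ell$ is bad differ by at least $s$, so we may assume that $s<M^2$.

Suppose that $\kappa\le1/(2D^*)$. Then $s\ge2$ and $\gamma=(a\pm\kappa)/s$, where $a$ is coprime to $s$ by minimality. No $D\in\dee_0$ is divisible by $s$. Hence $\|D\gamma\|\ge(1-D\kappa)/s\ge1/(2s)>\eta$ for all $D\in\dee_0$.

Now suppose that $\kappa>1/(2D^*)$. If $\ell$ is bad for $D$, then $\|D\kappa\|<M^2\eta$. So $D\kappa$ is within $M^2\eta$ of one of at most $D^*\kappa+2\le5D^*\kappa$ integers. Each of these accounts for at most $2M^2\eta/\kappa+1\le3M^2\eta/\kappa$ values of $D$. The total is at most $15M^2\eta D^*$, as claimed.
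\end{proofclaim}

For $D\in\dee_0$, let $\nu(D)$ be the sum over all blocks $W$ of the measure of the set of $\theta\in(0,1)$ such that $|L_W(\theta)|$ is bad for $D$. There are at most $2M$ blocks, so the average of $\nu$ is at most $240Q^2/M$ by Claim~\ref{cl:bad}. Thus the set $\dee=\{D\in\dee_0:\nu(D)\le480Q^2/M\}$ has at least $D^*/(2Q)$ members.

Let $D_0=\max\dee$. The members of $\dee$ are distinct modulo $D_0$, and every proper subgroup of $\mathbb Z/D_0\mathbb Z$ has order at most $D_0/\Delta^{1/5}\le|\dee|/2$. By Kneser's theorem, adding $\dee$ to a nonempty set of residues either gives all residues or increases its size by at least $D^*/(4Q)$. Hence $\Delta$ is congruent modulo $D_0$ to a sum $D_1+\dots+D_h$ of $h=4Q$ members of $\dee$. This sum is at most $\Delta/2$. We complete it to $\Delta$ with terms $D_{h+1}=\dots=D_r=D_0$. Note that $\alpha_j\ge1/(QM^4)\ge M^{-5}$ for all $j$.

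Consider a proportional partition, and let $L$ be a part or a level set. Put $\ell=|L|$, $\ell_j=|T_j\cap L|$ and $n_j=|S_j\cap L|$. By \eqref{eq:prop},
\[
n_j\le\lceil D_j\ell_j/B_j\rceil\qquad\text{and}\qquad\ell_{j+1}\le\lceil B_{j+1}\ell_j/B_j\rceil.
\]
Induction now gives the following, for any real number $a$.
\begin{equation}\label{eq:persist}
\text{If $\ell_j\le aB_j$ and $aD_i\in\mathbb Z$ for all $i\ge j$, then $n_i\le aD_i$ for all $i\ge j$.}
\end{equation}
If $L$ is a part, then $a=2$ gives $n_j\le2D_j$ for all $j$, and summing over $j$ forces equality.

For $j\le h$ we have $\ell_{j+1}/B_{j+1}\le\ell_j/B_j+2/\Delta$. Therefore $D_j\ell_j/B_j\le\alpha_j\ell+\eta$ for $j\le h+1$. Using \eqref{eq:persist} with $j=h+1$ and $a=\lceil\alpha_{h+1}\ell+\eta\rceil/D_0$, we obtain
\begin{equation}\label{eq:ceil}
n_j\le\lceil\alpha_j\ell+\eta\rceil\qquad\text{for all }j.
\end{equation}
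In particular $n_j-\alpha_j\ell\le1+\eta$. If $\ell$ is not bad for $D_j$, we can do better.
\begin{itemize}
\item If $\|\alpha_j\ell\|\ge\eta$, then \eqref{eq:ceil} gives $n_j-\alpha_j\ell\le1-\eta$.
\item Otherwise $\ell=a\Delta+g$ for integers $a,g$ with $\alpha_j|g|\le1/2$. If $g\ge1$, then \eqref{eq:ceil} gives $n_j\le aD_j+1\le\alpha_j\ell+1-\alpha_j$. If $g\le0$, then \eqref{eq:persist} gives $n_j\le aD_j\le\alpha_j\ell+1/2$.
\end{itemize}
So $n_j-\alpha_j\ell\le1-1/(QM^4)$ unless $\ell$ is bad for $D_j$. Integrating over the level sets of $W$, we find that
\begin{align*}
\ip{w_W^*}{y^{(j)}}&=\int_0^1\bigl(|S_j\cap L_W(\theta)|-\alpha_j|L_W(\theta)|\bigr)\,d\theta\\
&\le1-\frac1{QM^4}+2\eta\,\nu(D_j)\le1-M^{-5}.\qedhere
\end{align*}
\end{proof}

Fix these numbers $D_j$, and note that $r\le M^5$ and $1/\alpha_j=\Ot(1)$. The second lemma supplies a random proportional partition. Its proof combines the dependent rounding of Gandhi, Khuller, Parthasarathy and Srinivasan \cite{GKPS} with a dimension count in the style of Beck and Fiala \cite{BF}.

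\begin{lemma}\label{lem:round}
There is a random proportional partition such that, for every $j$,
\begin{enumerate}[(i)]
\item $\ip{\one_C}{y^{(j)}}=\Ot(1)$ for every cell $C$,
\item for each fixed $w\in\mathbb R^V$, we have $|\ip{w}{y^{(j)}}|\le M^{10}\|w\|_2$ with probability at least $1-e^{-M^2/2}$, and
\item given the sizes $|S_j\cap P|$ for all atoms $P$, the sets $S_j\cap P$ are independent and uniformly distributed.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $S_1,\dots,S_{j-1}$ have been chosen, so that $T_j$ is known and has $2B_j$ vertices in each part. Start with the vector $x=(D_j/B_j)\one_{T_j}$, and write $x(L)=\sum_{v\in L}x_v$. We move $x$ at random until it becomes a $0$-$1$ vector, which will be $\one_{S_j}$.

Call $v$ \emph{fractional} if $0<x_v<1$, and call a level set $L$ \emph{tight} if $x(L)$ is an integer. Group the fractional vertices by the smallest tight set containing them, with one further group for those in no tight set. Since level sets are nested or disjoint and $x(V)$ is an integer, $x$ has an integer sum on each group. Form a bipartite multigraph in which each fractional vertex is an edge joining its part to its group. It has no node of degree one, so it has a cycle if it has an edge. Each cycle has at most $2m$ edges and defines an alternating $\pm1$ vector whose sum on every part and every group is zero.

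If there are $f>5M$ fractional vertices, then there are at most $f/2$ nonempty groups. The cycle vectors then span a space of dimension at least $f/2-m>2M$. There are $q\le2M$ cells, so some nonzero combination of $q+1$ cycle vectors also has sum zero on every cell. We take this combination as our direction. If $f\le5M$, we take any cycle vector. In either case the direction has at most $3M^2$ nonzero coordinates.

Follow the direction, forwards or backwards, until a further coordinate or level set sum becomes an integer. Choose between the two moves with probabilities that give the step mean zero. Part sums never change, and neither does a coordinate or level set sum that has become an integer. So the process ends, and its result satisfies \eqref{eq:prop}. Let $z^{(j)}=\one_{S_j}-(D_j/B_j)\one_{T_j}$ be the total change. Cell sums change only once $f\le5M$, so $|\ip{\one_C}{z^{(j)}}|\le5M$ for each cell $C$.

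Let $\|w\|_2=1$ and $\lambda=1/(12M^2)$, and define
\[
\Psi(x)=\lambda\sum_v\bigl(w_vx_v+w_v^2x_v(1-x_v)\bigr).
\]
A step $t$ changes $\Psi$ by $Y-\lambda\sum_vw_v^2t_v^2$, where $Y=\lambda\sum_v(w_v+w_v^2(1-2x_v))t_v$ has conditional mean zero. We have $|Y|\le2\lambda\sum_v|w_vt_v|\le1/2$, and the Cauchy--Schwarz inequality gives $Y^2\le\lambda\sum_vw_v^2t_v^2$. Since $e^{Y-Y^2}\le1+Y$, the process $e^{\Psi(x)}$ is a supermartingale. Hence $\Ex\exp(\lambda\ip{w}{z^{(j)}})\le e^{\lambda/4}\le2$, and so
\[
\Pb\bigl(|\ip{w}{z^{(j)}}|>12M^4\bigr)\le4e^{-M^2}.
\]
The identity $\one_{T_{i+1}}/B_{i+1}=\one_{T_i}/B_i-z^{(i)}/B_{i+1}$ yields
\[
y^{(j)}=z^{(j)}-\sum_{i<j}\frac{D_j}{B_{i+1}}z^{(i)}.
\]
This has at most $M^5$ terms, with coefficients of absolute value at most $1$. Both (i) and (ii) follow.

Finally, permute each atom uniformly at random, independently of everything else. This gives (iii). It preserves proportionality and (i), since all the sets involved are unions of atoms. It preserves (ii), since permuting the coordinates of $w$ does not change its norm.
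\end{proof}

\section{Properties of a random class}\label{sec:random}

Take the random partition of Lemma~\ref{lem:round}, fix $j$, and write $S,D,\alpha,y$ for $S_j,D_j,\alpha_j,y^{(j)}$. For a vertex $v$, an edge $uv$ and a block $W$, define
\[
\xi_v=|N(v)\cap S|-D=\sum_{x\in N(v)}y_x,\qquad\xi_{uv}=\xi_u+\xi_v,\qquad f_W=\sum_{e\in E(H[S\cap W])}\xi_e.
\]
This section is devoted to the following lemma. Its main point is (d): unless the numbers $\xi_e$ vary widely, each surplus vertex of $S$ in $W$ contributes at most about $D^2$ to $f_W$.

\begin{lemma}\label{lem:random}
With probability at least $1-M^{-6}$, the following all hold.
\begin{enumerate}[(a)]
\item For each vertex $v$ and each union $R$ of cells, $|N(v)\cap S\cap R|=\alpha|N(v)\cap R|+\Ot(\sqrt\Delta)$.
\item For all vertices $u,u'$, if $H$ has $t$ walks of length $3$ from $u$ to $u'$, then $\alpha^2t+\Ot(\Delta^{1.5})$ of them have both inner vertices in $S$.
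\item For each union $R$ of cells, both $\sum_{v\in S\cap R}\xi_v$ and $e(S\cap R,S\setminus R)-\alpha^2\cut(R)$ are $\Ot\bigl(\Delta+\sqrt{\Delta\cut(R)}\bigr)$.
\item For each block $W$,
\[
\sum_{e\in E(H[S\cap W])}|\xi_e|>\Delta^{2.1}\qquad\text{or}\qquad f_W\le D^2\ip{\hat w_W}{y}+\Delta^{1.97}.
\]
\end{enumerate}
\end{lemma}

We need two facts about sampling without replacement. Condition on all the sizes $|S\cap P|$, and let $X_v$ be the indicator of $v\in S$. The spectral gap of the Bernoulli--Laplace model \cite{DS}, applied to each atom, gives for every real function $g$ on subsets of $V$
\[
\Var g(S)\le\sum_P\frac1{|P|}\sum_{x,x'\in P}\Ex\Bigl[X_x(1-X_{x'})\bigl(g(S)-g(S-x+x')\bigr)^2\Bigr].
\]
Compare both values of $g$ with $g(S-x)$, and use the symmetry between $x$ and $x'$. For any numbers $c_x$ that are constant on each atom, this yields
\begin{equation}\label{eq:var}
\Var g(S)\le4\sum_{x\text{ typical}}\Ex\Bigl[X_x\bigl(g(S)-g(S-x)-c_x\bigr)^2\Bigr].
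\end{equation}
Second, let $Y$ be the sum of a sample of fixed size, drawn without replacement from a list of numbers in $[0,2]$, and let $\sigma^2=\Var Y>0$. By H\"oglund's Berry--Esseen theorem \cite{Hog}, the distribution function of $(Y-\Ex Y)/\sigma$ differs from the standard normal one by $O(1/\sigma)$. So for every interval $I$ of length at least $1$,
\begin{equation}\label{eq:BE}
\Pb(Y\in I)=O(|I|/\sigma).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
Let $\Pi$ be the orthogonal projection that averages a vector over each atom. Let $\mathcal E$ be the event that $|\ip wy|\le M^{10}\|w\|_2$ for all of the following vectors $w$:
\begin{itemize}
\item the indicators of the atoms, of the sets $N(v)\cap C$ for cells $C$, and of the sets $N(v)\cap N(u')$;
\item the vectors $v\mapsto\one_{N(u)}(v)\,|N(v)\cap N(u')|$;
\item the restrictions of $o_R$ to $R$ and to $V\setminus R$, for unions $R$ of cells;
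\item the vectors $\Pi(w_W-\hat w_W)$.
\end{itemize}
The list has at most $e^{2M}$ members, so $\mathcal E$ fails with probability at most $e^{-2M}$. It implies (a). It also implies (b), since the walks in question number $\sum_{v\in N(u)\cap S}|N(v)\cap N(u')\cap S|$, and we may estimate first the summands and then the sum.

With probability at least $1-e^{-M}$, the sizes $|S\cap P|$ are such that $\mathcal E$ fails with conditional probability at most $e^{-M}$. Fix such sizes. \emph{All probabilities in the rest of this proof are conditional on them.} Put $\rho_v=\Ex X_v$, so that $\rho-\alpha\one_V=\Pi y$. This vector is now fixed, so any bound on it that follows from $\mathcal E$ is valid. Using the numbers of atoms of each kind, and \eqref{eq:hat}, we obtain
\begin{gather}
\|\Pi y\|_1=\Ot(\sqrt\Delta),\qquad\|\Pi y\|_2^2=\Ot(\Delta^{0.11}),\label{eq:rho}\\
\ip{w_W}{\Pi y}=\ip{\hat w_W}{y}+\Ot(\Delta^{-0.045}).\label{eq:wy}
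\end{gather}
Moreover, $e^{-M}$ is smaller than any fixed negative power of $\Delta$. So each $\xi_v$, and each sum $\sum_{x\in N(v)\cap C}y_x$, has second moment $\Ot(\Delta)$ and fourth moment $\Ot(\Delta^2)$.

\begin{claim}\label{cl:c}
Property (c) fails with probability at most $M^{-7}$.
\end{claim}

\begin{proofclaim}
Let $\Gamma(R,R')=\sum_{u\in R}\sum_{v\in N(u)\cap R'}y_uy_v$. For cells $C$ and $C'$,
\[
|\Ex\,\Gamma(C,C')|\le\|\Pi y\|_1^2+\sum_{u,v}|\Cov(X_u,X_v)|=\Ot(\Delta),
\]
because the last sum is at most $n$. Deleting $x$ from $S$ changes $\Gamma(C,C')$ by at most $|\sum_{v\in N(x)\cap C}y_v|+|\sum_{v\in N(x)\cap C'}y_v|$. So its variance is $\Ot(\Delta^2)$ by \eqref{eq:var}. By Chebyshev's inequality, with probability at least $1-M^{-8}$ all the $\Gamma(C,C')$ are $\Ot(\Delta)$, and then the same is true for unions of cells. Now
\begin{align*}
\sum_{v\in S\cap R}\xi_v&=D\ip{\one_R}{y}-\alpha\sum_{x\in R}o_R(x)y_x+\alpha\sum_{x\notin R}o_R(x)y_x+\Gamma(R,V),\\
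e(S\cap R,S\setminus R)&=\alpha^2\cut(R)+\alpha\ip{o_R}{y}+\Gamma(R,V\setminus R).
\end{align*}
Since $\|o_R\|_2^2\le2\Delta\cut(R)$, the claim follows from $\mathcal E$ and Lemma~\ref{lem:round}(i).
\end{proofclaim}

It remains to prove (d). Fix a block $W$, and write $o=o_W$. For an edge $e=uv$ of $H[W]$, let $\mu_e$ and $\sigma_e^2$ be the mean and variance of $\xi_e$. Put $\tau_e^2=\mu_e^2+\sigma_e^2=\Ot(\Delta)$ and $\pi_e=\Ex X_uX_v$. If $u$ and $v$ lie in different atoms, then $\pi_e=\rho_u\rho_v$. If they share an atom $P$, then $|\pi_e-\rho_u\rho_v|\le1/|P|$. Thus \eqref{eq:rho} gives
\begin{equation}\label{eq:pi}
\sum_e(\pi_e-\alpha^2)^2=\Ot(\Delta^{1.11}).
\end{equation}
Here and below, $\sum_e$ ranges over $E(H[W])$.

\begin{claim}\label{cl:noisy}
If $\sum_e\tau_e^2>\Delta^{2.8}$, then the first alternative in (d) holds with probability $1-\Ot(\Delta^{-0.02})$.
\end{claim}

\begin{proofclaim}
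Let $E^*$ be the set of edges of $H[W]$ with $\tau_e\ge\Delta^{0.39}$. The other edges contribute at most $M\Delta^{2.78}$ to $\sum_e\tau_e^2$, so $|E^*|\ge\Delta^{1.79}$.

Each $e\in E^*$ satisfies $\Pb(|\xi_e|\le\Delta^{0.33})=\Ot(\Delta^{-0.04})$. Indeed, if $\sigma_e<\Delta^{0.37}$, then $|\mu_e|\ge\Delta^{0.39}/2$ and Chebyshev's inequality applies. Otherwise, the contribution of some atom to $\xi_e$ has standard deviation at least $\Delta^{0.37}/M$. We then condition on the other atoms and use \eqref{eq:BE}. By Markov's inequality, with probability $1-\Ot(\Delta^{-0.02})$ at most $\Delta^{-0.02}|E^*|$ edges of $E^*$ have $|\xi_e|\le\Delta^{0.33}$.

The number of edges of $E^*$ inside $S$ has mean $\alpha^2|E^*|+\Ot(\Delta^{1.555})$ by \eqref{eq:pi}, and variance $\Ot(\Delta^3)$ by \eqref{eq:var}. So it is at least $\alpha^2|E^*|/2$ with probability $1-\Ot(\Delta^{-0.5})$. When both events occur, the sum in (d) is at least $\alpha^2|E^*|\Delta^{0.33}/3>\Delta^{2.1}$.
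\end{proofclaim}

\begin{claim}\label{cl:mean}
If $\sum_e\tau_e^2\le\Delta^{2.8}$, then $\Ex f_W\le D^2\ip{\hat w_W}{y}+\Ot(\Delta^{1.955})$.
\end{claim}

\begin{proofclaim}
We have
\[
\Ex f_W=\alpha^2\sum_e\mu_e+\sum_e(\pi_e-\alpha^2)\mu_e+\sum_{e=uv}\Cov(X_uX_v,\xi_e).
\]
By \eqref{eq:cut} and \eqref{eq:wy}, the first term is
\[
\alpha^2\sum_{u\in W}(\Delta-o(u))\,\Ex\xi_u=D^2\ip{w_W}{\Pi y}+\Ot(\Delta^{1.51})=D^2\ip{\hat w_W}{y}+\Ot(\Delta^{1.955}).
\]
The second is $\Ot(\Delta^{1.955})$ by \eqref{eq:pi} and the Cauchy--Schwarz inequality.

For the third, fix $e=uv$ with $\pi_e>0$. Let $a=\one_{N(u)}+\one_{N(v)}$, so that $\xi_e=\ip ay$ and $a_u=a_v=1$. Let $P$ be the atom of $u$, and let $\phi_u$ be the proportion of $P\setminus\{u,v\}$ on which $a$ vanishes, or $0$ if that set is empty. Define $\phi_v$ in the same way. Conditioning on $u,v\in S$ moves probability $1-\rho_u$ to $u$, taking it evenly from $P\setminus\{u,v\}$, and does the same for $v$. This raises the mean of $\xi_e$ by at most $(1-\rho_u)\phi_u+(1-\rho_v)\phi_v$. Since $\pi_e\le\min\{\rho_u,\rho_v\}$,
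\[
\Cov(X_uX_v,\xi_e)\le\rho_u(1-\rho_u)\phi_u+\rho_v(1-\rho_v)\phi_v.
\]
The term for $u$ is at most $1$, and it is $0$ if $u$ is exceptional. At most $nM^2\Delta^{0.9}$ ordered edges $(u,v)$ have $u$ typical and $|N(v)\cap P|<\Delta^{0.9}$. When $|N(v)\cap P|\ge\Delta^{0.9}$, the variance contributed by $P$ alone gives
\[
\sigma_e^2\ge\frac{\rho_u(1-\rho_u)}{|P|-1}\sum_{\{x,x'\}\subseteq P}(a_x-a_{x'})^2\ge\tfrac12\rho_u(1-\rho_u)\phi_u\Delta^{0.9}.
\]
So the covariances sum to at most $nM^2\Delta^{0.9}+4\Delta^{-0.9}\sum_e\sigma_e^2=\Ot(\Delta^{1.9})$.
\end{proofclaim}

\begin{claim}\label{cl:variance}
If $\sum_e\tau_e^2\le\Delta^{2.8}$, then $\Var f_W=\Ot(\Delta^{3.91})$.
\end{claim}

\begin{proofclaim}
Let $x\in S$ be typical, and put $N_x=N(x)\cap S\cap W$. If $x\notin W$, then deleting $x$ from $S$ changes $f_W$ by at most $\Delta\,o(x)$. If $x\in W$, it decreases $f_W$ by
\[
\sum_{u\in N_x}\bigl(\xi_{xu}+|N(u)\cap S\cap W|-1\bigr).
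\]
Here $|N(u)\cap S\cap W|=D-\xi_x+\xi_{xu}+O(o(u))$ and $|N_x|=D+\xi_x+O(o(x))$. The decrease is therefore
\[
D^2-\xi_x^2+2\sum_{u\in N_x}\xi_{xu}+O\bigl(\Delta\,o(x)+\Delta+\cut(W)\bigr).
\]
Apply \eqref{eq:var} with $c_x=D^2$ on $W$ and $c_x=0$ elsewhere. This gives
\[
\Var f_W=O\Bigl(\sum_x\Ex\xi_x^4+\Delta\sum_e\tau_e^2+\Delta^2\sum_{x\text{ typical}}o(x)^2+n\bigl(\Delta+\cut(W)\bigr)^2\Bigr).
\]
Typical vertices have $o(x)<\Delta^{0.9}$, so the third term is $\Ot(\Delta^{3.91})$ by \eqref{eq:cut}. The other terms are smaller than $\Delta^{3.91}$.
\end{proofclaim}

If $\sum_e\tau_e^2\le\Delta^{2.8}$, then Claims~\ref{cl:mean} and~\ref{cl:variance} and Chebyshev's inequality give the second alternative in (d) with probability $1-\Ot(\Delta^{-0.03})$. Otherwise Claim~\ref{cl:noisy} applies. A union bound over the at most $2M$ blocks, together with Claim~\ref{cl:c}, completes the proof.
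\end{proof}

\section{Theorems 1.6 and 1.2}\label{sec:final}

No more randomness is needed. We show that a heavy subgraph would contradict Lemma~\ref{lem:sizes}.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Since $r\le M^5$, some proportional partition satisfies (a)--(d) of Lemma~\ref{lem:random} for every $j$. By Lemma~\ref{lem:sizes}, it only remains to exclude heavy subgraphs. Fix $j$, and keep the notation of Section~\ref{sec:random}. Let $K=\Ot(\sqrt\Delta)$ bound the errors in (a), so that $|\xi_v|\le K$ for all $v$.

Suppose that $F$ is a $2D$-heavy subgraph of $H[S]$. We may assume that it has no isolated vertices. Let $U=V(F)$, and for $v\in U$ put
\[
b_v=|N(v)\cap S|-d_F(v)\ge0,\qquad\zeta_v=d_F(v)-D=\xi_v-b_v.
\]
Heaviness says that
\begin{equation}\label{eq:heavy}
\zeta_u+\zeta_v\ge1\qquad\text{for all }uv\in E(F).
\end{equation}
Hence $b_v\le2K$ and $|\zeta_v|\le3K$ for all $v\in U$. With $b=\sum_{v\in U}b_v$, we have $e(U,S\setminus U)\le b=\Ot(\Delta^{1.5})$.

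\begin{claim}\label{cl:R}
There is a union $R$ of cells such that $U\subseteq R$ and the set $Z=(S\cap R)\setminus U$ satisfies $|Z|\le4Mb/D$.
\end{claim}

\begin{proofclaim}
The graph $H[S]$ has at most $3\Delta^2b$ walks of length $3$ from $U$ to $S\setminus U$. By (b), $H$ has $\Ot(\Delta^{3.5})$ such walks. Let $Y$ be the set of vertices of $H$ with at least $D/2$ neighbors in $U$. Each edge leaving $Y$ is the middle edge of at least $(D/2)(D/2-K)$ of these walks, so $\cut(Y)=\Ot(\Delta^{1.5})$. Lemma~\ref{lem:cells}(ii) gives a union $R$ of cells with $|Y\triangle R|=\Ot(\sqrt\Delta)$. Also $U\subseteq Y$ and $|(S\cap Y)\setminus U|\le2b/D$. Therefore $|U\triangle(S\cap R)|=\Ot(\sqrt\Delta)$.

By (a) and Lemma~\ref{lem:cells}(i), every vertex has at least $D/(3M)$ neighbors in $S$ within its own cell. A vertex $v\in U\setminus R$ would thus have $b_v\ge D/(4M)>2K$, so $U\subseteq R$. Likewise, each vertex of $Z$ has at least $D/(4M)$ neighbors in $U$, which gives the bound on $|Z|$.
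\end{proofclaim}

\begin{claim}\label{cl:blocks}
The set $R$ is a union of blocks. Moreover, $b=\Ot(\Delta)$ and $|Z|=\Ot(1)$.
\end{claim}

\begin{proofclaim}
Summing \eqref{eq:heavy} over $E(F)$ gives $\sum_{v\in U}(D+\zeta_v)\zeta_v\ge0$, so $\sum_{v\in U}\zeta_v\ge-9K^2n/D$. Hence
\[
b=\sum_{v\in U}(\xi_v-\zeta_v)\le\sum_{v\in S\cap R}\xi_v+K|Z|+\Ot(\Delta).
\]
By Claim~\ref{cl:R} we have $K|Z|\le b/2$, so (c) gives $b=\Ot(\Delta+\sqrt{\Delta\cut(R)})$. On the other hand, $e(S\cap R,S\setminus R)\le b+\Delta|Z|=\Ot(b)$. A second use of (c) shows that $\cut(R)=\Ot(\Delta+\sqrt{\Delta\cut(R)})$, and so $\cut(R)=\Ot(\Delta)$. The bounds on $b$ and $|Z|$ follow. Since $\cut(R)<\Delta^{1.01}$, no cell in $R$ is linked to a cell outside $R$.
\end{proofclaim}

Let $W$ be the first block contained in $R$, and write $o=o_W$ and $F'=F[U\cap W]$. At most $b+\Delta|Z|=\Ot(\Delta)$ edges of $H[S\cap W]$ are missing from $F'$. Their values $|\xi_e|$ therefore sum to $\Ot(\Delta^{1.5})$.

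\begin{claim}\label{cl:upper}
$f_W\le D^2\ip{\hat w_W}{y}+\Delta^{1.97}$.
\end{claim}

\begin{proofclaim}
By (c) and \eqref{eq:cut},
\[
f_W=\sum_{v\in S\cap W}\bigl(D+\xi_v+O(o(v))\bigr)\xi_v=\Ot(\Delta^{2.005}).
\]
Every edge $e$ of $F'$ has $\xi_e\ge1$. So the sum of $|\xi_e|$ over $E(H[S\cap W])$ is at most $f_W+\Ot(\Delta^{1.5})<\Delta^{2.1}$. The second alternative in (d) must therefore hold.
\end{proofclaim}

Let $J=\{x:w_W^*(x)\ne\hat w_W(x)\}$. Each $x\in J$ has at least $\Delta^{0.9}$ neighbors in $W$, and at least $\Delta^{0.9}$ neighbors in an earlier block. So $x$ is exceptional, $\hat w_W(x)=w_W(x)$, and $|J|=\Ot(\Delta^{0.11})$. The earlier block is disjoint from $U$, and by (a) it contains more than $2K$ neighbors of $x$ in $S$. Hence $J\cap U=\emptyset$.

\begin{claim}\label{cl:lower}
$f_W\ge D^2\bigl(1+\sum_{x\in J\cap S}\hat w_W(x)\bigr)-\Ot(\Delta^{1.61})$.
\end{claim}

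\begin{proofclaim}
Since $\xi_v=\zeta_v+b_v$ on $U$,
\begin{equation}\label{eq:twosums}
f_W\ge\sum_{uv\in E(F')}(\zeta_u+\zeta_v)+\sum_{v\in U\cap W}d_{F'}(v)\,b_v-\Ot(\Delta^{1.5}).
\end{equation}
Note that $d_{F'}(v)\ge D+\zeta_v-o(v)$ for all $v\in U\cap W$.

Let $U^+=\{v\in U\cap W:\zeta_v\ge1\}$. The numbers $\zeta_v$ are integers. So \eqref{eq:heavy} shows that $U^+$ meets every edge $uv$ of $F'$, and that $\zeta_u+\zeta_v\ge|\{u,v\}\cap U^+|$. The first sum in \eqref{eq:twosums} is therefore at least
\[
\sum_{v\in U^+}d_{F'}(v)\ge D|U^+|-\cut(W).
\]
To bound $|U^+|$, let $U^\circ=\{v\in U\cap W:o(v)\le\sqrt\Delta\}$. This set omits only $\Ot(\Delta^{0.51})$ vertices of $U\cap W$. It is nonempty, since $|U\cap W|\ge D/(3M)-|Z|$. Each of its vertices has at least $D-3K-\sqrt\Delta$ neighbors in $F'$. If some $v\in U^\circ$ is outside $U^+$, then all its neighbors in $F'$ are in $U^+$. Otherwise $U^\circ\subseteq U^+$, and all but $\Ot(\Delta^{0.51})$ of the neighbors in $F'$ of any $v\in U^\circ$ are in $U^+$. Either way $|U^+|\ge D-\Ot(\Delta^{0.51})$. So the first sum is at least $D^2-\Ot(\Delta^{1.51})$.

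The second sum in \eqref{eq:twosums} is at least
\[
D\sum_{v\in U\cap W}b_v-3Kb-2K\cut(W)\ge D\,e(U\cap W,J\cap S)-\Ot(\Delta^{1.51}),
\]
because $J\cap U=\emptyset$. By (a), each $x\in J$ has at least $D\hat w_W(x)-K-|Z|$ neighbors in $U\cap W$. Since $D|J|(K+|Z|)=\Ot(\Delta^{1.61})$, the claim follows.
\end{proofclaim}

The function $w_W^*$ vanishes on $J$ and equals $\hat w_W$ elsewhere, and $y\le\one_S$. Claims~\ref{cl:upper} and~\ref{cl:lower} therefore give
\[
\ip{w_W^*}{y}\ge\ip{\hat w_W}{y}-\sum_{x\in J\cap S}\hat w_W(x)\ge1-\Ot(\Delta^{-0.03})>1-M^{-5}.
\]
This contradicts Lemma~\ref{lem:sizes}.
\end{proof}

We can now put the two ingredients together.

\begin{mainagain}
There is a constant $\varepsilon>0$ with the following property. If $\Delta(H)\le\Delta$ and $|V(H)|\le\Delta^{1+\varepsilon}$, and $G$ arises from $H$ by gluing in disjoint cliques of order at most $2\Delta$, then $\chi(G)\le2\Delta$.
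\end{mainagain}

\begin{proof}
Take $c$ from Theorem~\ref{thm:split}. Choose $\Delta_0$ so that $\Delta_0^{c/2}\ge8$ and that theorem holds for all $\Delta\ge\Delta_0$. Choose $0<\varepsilon\le c/2$ with $\Delta_0^\varepsilon\le2$, and let $n=|V(H)|$. If $\Delta<\Delta_0$, then $n\le2\Delta$ and the conclusion is trivial. So assume that $\Delta\ge\Delta_0$.

Partition $V(H)$ into the glued cliques and single vertices, and merge two sets whenever their union has at most $2\Delta$ vertices. At most $n/\Delta+1$ sets remain. Enlarge each to size $2\Delta$ with isolated vertices. The graph now has $n_1\le2n+2\Delta$ vertices.

Next add $n_1$ new vertices, divided into parts of size $2\Delta$ and arranged cyclically. Taking the old vertices $v$ in turn, join $v$ to the next $\Delta-d(v)$ new vertices around the cycle. The amounts by which the new vertices fall short of degree $\Delta$ then differ by at most one, lie in $[0,n_1-1]$, and have an even sum. Any such sequence is the degree sequence of a graph, and we place that graph on the new vertices.

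The result is a $\Delta$-regular graph $H'\supseteq H$ on at most $8\Delta^{1+\varepsilon}\le\Delta^{1+c}$ vertices. Its vertices are partitioned into parts $V_i$ of size $2\Delta$, and each glued clique lies inside a part. Apply Theorem~\ref{thm:split} to $H'$. By Theorem~\ref{thm:prime}, each $H'[S_j]$ has a proper $2D_j$-coloring in which the vertices of each set $S_j\cap V_i$ receive distinct colors. Use disjoint sets of colors for different $j$, and restrict to $V(H)$. This properly colors $G$ with $\sum_j2D_j=2\Delta$ colors.
\end{proof}

\end{document}
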